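\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Non-vanishing of class group twists of Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hecke--Maass newform, and let $K$ be an imaginary quadratic field of large discriminant $-D$ in which the primes dividing the level split. We prove that $L(1/2,f\times\chi)\neq0$ for at least $D^{1/8-o(1)}$ characters $\chi$ of the class group of $K$. The exponent previously available was $1/60$. In place of subconvexity, the proof uses the values of $f$ at Heegner points high in the cusp.
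\end{abstract}

\maketitle

\section{Introduction}

The non-vanishing problem of Michel and Venkatesh \cite{MV} concerns the twists of an automorphic form by the class group characters of a varying imaginary quadratic field. Let $f$ be a Hecke--Maass newform of weight $0$, level $N$, trivial nebentypus and Laplace eigenvalue $1/4+t^2$. Let $K$ be the quadratic field of discriminant $-D<-4$, with class group $\mathrm{Cl}_K$ and class number $h=D^{1/2+o(1)}$. We assume throughout the Heegner hypothesis
\begin{equation}\label{eq:heegner}
\text{every prime dividing $N$ splits in $K$,}
\end{equation}
which is empty when $N=1$. A character $\chi$ of $\mathrm{Cl}_K$ gives rise to a theta series of weight $1$ and level $D$, and $L(s,f\times\chi)$ denotes its Rankin--Selberg convolution with $f$. The problem is to give a lower bound for
\begin{equation}
\NN(f,D)=\#\{\chi\in\widehat{\mathrm{Cl}}_K: L(1/2,f\times\chi)\neq0\}.
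\end{equation}
All the root numbers in this family are $+1$, so the usual expectation is the following.

\begin{conjecture}\label{conj}
For fixed $f$, we have $\NN(f,D)\sim h$ as $D\to\infty$.
\end{conjecture}

The difficulty is that the family is very small. It has about $D^{1/2}$ members, of conductor about $D^2$, and the second moment that mollification would require is out of reach. For an even form of level one, Michel and Venkatesh showed that
\begin{equation}\label{eq:MV}
\NN(f,D)\gg_{f,\delta}D^{\delta}
\end{equation}
for every $\delta<1/2700$. They express the first moment, through Waldspurger's formula \cite{Wald} and Parseval's identity, as the $L^2$ mass of $f$ on the Heegner points of discriminant $-D$. Duke's theorem \cite{Duke} then shows that this moment has order $h$. Hence any subconvexity bound
\begin{equation}\label{eq:subconvex}
L(1/2,f\times\chi)\ll_{f,\varepsilon}D^{1/2-\delta_0+\varepsilon}
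\end{equation}
gives \eqref{eq:MV} for $\delta<\delta_0$. They used the bound of Harcos and Michel \cite{HM}. Recently Humphries and Yang \cite{HY} obtained $\delta_0=1/64$, and Yang \cite[Theorem C]{Yang} obtained $\delta_0=1/60$. To our knowledge, $\delta<1/60$ is the best range in \eqref{eq:MV} that follows from the literature.

Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an effective constant $D_0(t)$ with the following property. If \eqref{eq:heegner} holds, $D\ge D_0(t)$, and $N\le D^{1/2}(\log D)^{-100}$, then
\begin{equation}\label{eq:main}
\NN(f,D)\ \ge\ 2\Big(\frac{D}{N^2}\Big)^{1/8}(\log D)^{-5/4}.
\end{equation}
In particular, \eqref{eq:MV} holds for every $\delta<1/8$.
\end{theorem}

Remarks. For fixed $f$ the theorem produces $h^{1/4-o(1)}$ characters, so it falls short of Conjecture \ref{conj}. To obtain the same exponent from the first moment, one would need \eqref{eq:subconvex} with $D^{3/8+\varepsilon}$ on the right, which is a bound of Burgess strength. The proof also applies to unramified anticyclotomic characters of any fixed infinity type.

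The substance of the paper is Theorem \ref{thm:precise}, which bounds $\NN(f,D)$ from below by the number of small odd integers composed of primes that split in $K$. To count these integers for \emph{every} $D$, we use the recent theorem of OpenAI \cite{OpenAI} that Dirichlet $L$-functions have no zeros with $\mathrm{Re}(s)>7/8$. That result is used nowhere else. For $N\le D^{1/2-\varepsilon}$, a classical zero-density estimate can replace it if one omits $O_\varepsilon(Q^\varepsilon)$ of the discriminants with $D\le Q$; see Section \ref{sec:primes}.

We now describe the method. The values of $f$ at the Heegner points form a function $\Phi$ on $\mathrm{Cl}_K$, and $L(1/2,f\times\chi)\ne0$ whenever the Fourier coefficient of $\Phi$ at $\chi$ is non-zero. The number of non-zero Fourier coefficients is the rank of the matrix $(\Phi(\fa\mathfrak b))$, so it is enough to find one large non-singular minor. We take $\fa$ and $\mathfrak b$ to be integral ideals of norms $a,b\le X$. When $\fa\mathfrak b$ is primitive and $N=1$, its Heegner point has imaginary part $\sqrt D/(2ab)$. Thus, up to a bounded power of $D$, we expect
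\begin{equation}\label{eq:sketch}
|\Phi(\fa\mathfrak b)|\approx\exp\Big(-\frac{\pi\sqrt D}{ab}\Big).
\end{equation}
These values are far too small to affect any moment, but the rank is insensitive to their size. We have no useful control over their signs. However, if the norms are distinct and $X^4$ is a little smaller than $\sqrt D$, then one term in the expansion of the determinant exceeds all the others combined, and the signs do not matter. This condition on $X$ is the source of the exponent $1/8$.

Several ingredients have earlier counterparts. The Fourier analysis on $\mathrm{Cl}_K$ is that of \cite{MV}, and its relation with the matrix $(\Phi(\fa\mathfrak b))$ goes back to Dedekind's group determinant. A unique dominant term in a determinant is the notion of non-singularity used in tropical linear algebra \cite{DSS}. The widely separated sizes of singular moduli near the cusp are used by K\"uhne \cite{Kuhne} and by Bilu, Masser and Zannier \cite{BMZ}. Exponentially small periods near the cusp are used in \cite{BDLP} to show that generalized Heegner cycles have infinite order.

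There is also work on neighboring families. When $f$ is replaced by an Eisenstein series, one obtains the class group $L$-functions, for which mollification is possible \cite{Blomer,Yang2}. Burungale and Tian \cite{BT} treat holomorphic forms by algebraic methods. Nordentoft \cite{Nord} extends the approach of \cite{MV} to other infinity types and to several forms, and Liu, Masri and Young \cite{LMY} study the present family as the level varies.

Section \ref{sec:notation} collects standard facts. Theorem \ref{thm:precise} is proved in Section \ref{sec:proof}, with the help of a lemma on determinants that is proved independently in Section \ref{sec:det}. We deduce Theorem \ref{thm:main} in Section \ref{sec:primes}.

\section{Notation and standard results}\label{sec:notation}

We write $z=x+iy$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to the nearest integer. Fix an integer $k\ge0$. For Theorem \ref{thm:main}, only $k=0$ is needed. Implied constants may depend on $t$ and $k$, but never on $N$ or $D$.

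\subsection{Fourier expansions}
Let $W_{\mu,it}$ be the Whittaker function. We normalize $f$ so that
\[
f(z)=\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}\,W_{0,it}(4\pi my)\big(e(mx)+\epsilon_f\, e(-mx)\big),
\]
where $\epsilon_f=\pm1$ is the parity and the $\lambda(m)$ are the Hecke eigenvalues. We need only $\lambda(1)=1$ and the trivial bound
\begin{equation}\label{eq:trivial}
|\lambda(m)|\le m^{-1/2}\sum_{d\mid m}d\le m^{3/2}.
\end{equation}
Let $R_{2j}=iy\,\partial_x+y\,\partial_y+j$ be the raising operator, and put $F=(-1)^kR_{2k-2}\cdots R_0f$. Thus $F=f$ if $k=0$. We have
\begin{equation}\label{eq:automorphy}
F(\gamma z)=\Big(\frac{cz+d}{|cz+d|}\Big)^{2k}F(z),\qquad \gamma=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in\Gamma_0(N).
\end{equation}
The recurrences for Whittaker functions \cite[9.234]{GR} give
\begin{equation}\label{eq:fourier}
F(z)=\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}\Big(W_{k,it}(4\pi my)e(mx)+\omega\, W_{-k,it}(4\pi my)e(-mx)\Big),
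\end{equation}
where $\omega=(-1)^k\epsilon_f\prod_{0\le j<k}\big((j+\frac12)^2+t^2\big)$. By \cite[9.227]{GR},
\begin{equation}\label{eq:whittaker}
W_{\pm k,it}(u)=u^{\pm k}e^{-u/2}\big(1+O(u^{-1})\big),\qquad u\ge1.
\end{equation}

\subsection{Heegner points}
Let $L'\subset L$ be lattices in $\C$ with $L/L'\cong\Z/N\Z$. We may write
\begin{equation}\label{eq:pair}
(L',L)=w\cdot(\Z z+\Z,\ \Z z+N^{-1}\Z),\qquad w\in\C^\times,\quad y>0.
\end{equation}
The pair $(z,w)$ is unique up to the substitutions $(z,w)\mapsto(\gamma z,(cz+d)w)$ with $\gamma\in\Gamma_0(N)$. By \eqref{eq:automorphy}, the number $F(L',L)=(w/|w|)^{-2k}F(z)$ is well defined, and
\begin{equation}\label{eq:homog}
F(\alpha L',\alpha L)=(\alpha/|\alpha|)^{-2k}F(L',L),\qquad\alpha\in\C^\times.
\end{equation}

Regard $K$ as a subfield of $\C$, and let $\OO$ be its ring of integers. For each split prime $p$, choose once and for all one of the two prime ideals above it, and call it $\mathfrak i(p)$. Extend $\mathfrak i$ completely multiplicatively to the positive integers composed of split primes. Then $\OO/\mathfrak i(a)\cong\Z/a\Z$. By \eqref{eq:heegner} we may set $\fn=\mathfrak i(N)$. For a fractional ideal $\fa$, define
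\begin{equation}
\Phi(\fa)=F(\fn\fa,\fa).
\end{equation}

\begin{lemma}\label{lem:point}
Suppose that every prime factor of $a$ splits in $K$. Then there is an integer $b$ with $b^2\equiv-D\pmod{4Na}$ such that
\[
\Phi(\mathfrak i(a))=F\Big(\frac{b+i\sqrt D}{2Na}\Big).
\]
\end{lemma}

\begin{proof}
The ideal $\fn\,\mathfrak i(a)=\mathfrak i(Na)$ is primitive of norm $Na$. It therefore has a basis $\{\beta,Na\}$, where $\beta=(b+i\sqrt D)/2$ and $b^2\equiv-D\pmod{4Na}$. The ideal $\mathfrak i(a)$ contains $\Z\beta+\Z a$. Both lattices have index $a$ in $\OO=\Z\beta+\Z$, so they are equal. Thus \eqref{eq:pair} holds with $w=Na$ and $z=\beta/(Na)$.
\end{proof}

\subsection{Periods and central values}
Let $\Psi_k$ be the set of unitary characters $\psi$ of the group of fractional ideals such that $\psi(\alpha\OO)=(\alpha/|\alpha|)^{2k}$ for all $\alpha\in K^\times$. Since $\OO^\times=\{\pm1\}$, this set is non-empty, and it is a coset of $\Psi_0=\widehat{\mathrm{Cl}}_K$. By \eqref{eq:homog}, the product $\psi(\fa)\Phi(\fa)$ depends only on the class of $\fa$. Put
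\begin{equation}\label{eq:period}
P(\psi)=\sum_{[\fa]\in\mathrm{Cl}_K}\psi(\fa)\Phi(\fa).
\end{equation}
Fourier inversion on $\mathrm{Cl}_K$, applied to $\psi_0\Phi$ for any one $\psi_0\in\Psi_k$, gives
\begin{equation}\label{eq:inversion}
\Phi(\fa)=\frac1h\sum_{\psi\in\Psi_k}P(\psi)\overline{\psi(\fa)}.
\end{equation}

Let $\pi$ be the cuspidal representation of $\mathrm{GL}_2(\A_\Q)$ generated by $f$, and let $\pi_K$ be its base change to $K$. For an idele $\xi$ of $K$ with associated ideal $\fa_\xi$, put
\[
\Omega_\psi(\xi)=(\xi_\infty/|\xi_\infty|)^{-2k}\psi(\fa_\xi).
\]
This character is trivial on $K^\times\A_\Q^\times$. We write $L(s,f\times\psi)=L(s,\pi_K\otimes\Omega_\psi)$, which for $k=0$ agrees with the notation of the introduction.

We use the following consequence of Waldspurger's theorem \cite[Th\'eor\`eme 2]{Wald}. \emph{Embed $K$ in $M_2(\Q)$, and let $\Omega$ be a character of $K^\times\A_\Q^\times\backslash\A_K^\times$. If}
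\begin{equation}\label{eq:toric}
\int_{K^\times\A_\Q^\times\backslash\A_K^\times}\phi(\xi)\Omega(\xi)\,d\xi\neq0
\end{equation}
\emph{for some smooth vector $\phi\in\pi$, then $L(1/2,\pi_K\otimes\Omega)\ne0$.}

\begin{lemma}\label{lem:wald}
If $\psi\in\Psi_k$ and $P(\psi)\neq0$, then $L(1/2,f\times\psi)\neq0$.
\end{lemma}

\begin{proof}
We recall how to write \eqref{eq:period} in the form \eqref{eq:toric}. Let $G\cong\mathrm{GL}_2$ be the automorphism group of the $\Q$-vector space $K$, so that $K^\times\subset G(\Q)$, and $G(\R)$ acts on $K\otimes\R=\C$. For $g\in G(\A_\Q)$ and a lattice $L\subset K$, let
\[
L_g=g_\infty^{-1}\big(K\cap g_{\mathrm{fin}}(L\otimes\widehat\Z)\big)\subset\C.
\]
This lattice depends only on the coset $G(\Q)g$. The function $\phi(g)=F(\fn_g,\OO_g)$ is a right translate of the usual adelic lift of $F$, so it is a smooth vector in $\pi$. For $\xi\in\A_K^\times$, equation \eqref{eq:homog} gives $\phi(\xi)=(\xi_\infty/|\xi_\infty|)^{2k}\Phi(\fa_\xi)$. Hence $\phi(\xi)\Omega_\psi(\xi)=\psi(\fa_\xi)\Phi(\fa_\xi)$, and the integral in \eqref{eq:toric} with $\Omega=\Omega_\psi$ is a positive multiple of $P(\psi)$.
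\end{proof}

\section{The non-vanishing theorem}\label{sec:proof}

In this section we prove the more precise result behind Theorem \ref{thm:main}. It requires no information on the zeros of $L$-functions. Define
\begin{equation}\label{eq:X}
H=\frac{\sqrt D}{N},\qquad X=\Big(\frac{H}{\log D}\Big)^{1/4},
\end{equation}
and let $\mathcal A$ be the set of odd integers $a$ with $1<a\le X$ all of whose prime factors split in $K$.

\begin{theorem}\label{thm:precise}
There is an effective constant $D_1(t,k)$ such that, if \eqref{eq:heegner} holds and $D\ge D_1(t,k)$, then
\begin{equation}
\#\{\psi\in\Psi_k:L(1/2,f\times\psi)\neq0\}\ \ge\ |\mathcal A|.
\end{equation}
\end{theorem}

There are three steps. We first reduce the theorem to the non-vanishing of a determinant. We then bound the entries from above and from below. Finally we apply Lemma \ref{lem:det}, which shows that such bounds on absolute values already force the determinant to be non-zero.

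\subsection{Reduction to a determinant}

\begin{proposition}\label{prop:rank}
Let $\fa_1,\dots,\fa_n$ be fractional ideals, and suppose that the matrix $M=(\Phi(\fa_i\fa_j))_{1\le i,j\le n}$ is non-singular. Then $L(1/2,f\times\psi)\neq0$ for at least $n$ characters $\psi\in\Psi_k$.
\end{proposition}

\begin{proof}
Let $v_\psi$ be the column vector with entries $\overline{\psi(\fa_i)}$. By \eqref{eq:inversion},
\[
M=\frac1h\sum_{\psi\in\Psi_k}P(\psi)\,v_\psi v_\psi^{\mathsf T}.
\]
Each summand has rank at most one, so at least $n$ of the $P(\psi)$ are non-zero. Now apply Lemma \ref{lem:wald}.
\end{proof}

\subsection{Values high in the cusp}
When $k=0$, the leading term of \eqref{eq:fourier} contains a sine or a cosine. For a lower bound we must keep away from its zeros.

\begin{lemma}\label{lem:cusp}
There is an effective constant $y_0=y_0(t,k)$ such that, if $y\ge y_0$ and $\|4x\|\ge e^{-\pi y}$, then
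\begin{equation}\label{eq:cusp}
\tfrac12\|4x\|\ \le\ \frac{|F(x+iy)|}{(4\pi y)^ke^{-2\pi y}}\ \le\ 6.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:whittaker}, the ratio of $|W_{k,it}(4\pi y)|$ to $(4\pi y)^ke^{-2\pi y}$ lies in $[1/2,2]$ when $y$ is large. Write $F(z)=W_{k,it}(4\pi y)B(z)$. It suffices to show that $\|4x\|\le|B(z)|\le3$.

By \eqref{eq:trivial} and \eqref{eq:whittaker}, the terms of \eqref{eq:fourier} with $m\ge2$ contribute to $B(z)$ an amount
\[
\ll\sum_{m\ge2}m^{k+1}e^{-2\pi(m-1)y}\ll e^{-2\pi y}.
\]
If $k\ge1$, then $B(z)=e(x)+O(y^{-2})$. This is enough, because $\|4x\|\le1/2$. If $k=0$, then
\[
B(z)=e(x)\pm e(-x)+O(e^{-2\pi y}).
\]
For either sign,
\[
2\ge|e(x)\pm e(-x)|\ge|\sin(4\pi x)|\ge2\|4x\|.
\]
For large $y$ the error term is at most $e^{-\pi y}\le\|4x\|$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:precise}}
Take $D_1=\exp(y_0)$. We may assume that $\mathcal A$ is non-empty, so that $X\ge3$. List its elements as $a_1>a_2>\dots>a_n$, and put $\fa_i=\mathfrak i(a_i)$. Then $\fa_i\fa_j=\mathfrak i(a_ia_j)$, whether or not $a_i$ and $a_j$ are coprime. By Lemma \ref{lem:point}, we have $\Phi(\fa_i\fa_j)=F(z_{ij})$, where $z_{ij}$ has real and imaginary parts
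\[
x_{ij}=\frac{b_{ij}}{2Na_ia_j},\qquad y_{ij}=\frac{H}{2a_ia_j},
\]
and $b_{ij}^2\equiv-D\pmod{4Na_ia_j}$.

We check the hypotheses of Lemma \ref{lem:cusp}. First, by \eqref{eq:X},
\[
y_{ij}\ge\frac{H}{2X^2}=\tfrac12X^2\log D\ge\log D\ge y_0.
\]
Next, let $p$ be a prime factor of $a_i$. It is odd and split, so $p\nmid2D$, and hence $p\nmid2b_{ij}$. Thus $4x_{ij}=2b_{ij}/(Na_ia_j)$ is not an integer. Since $a_ia_j\le X^2\le H$, it follows that
\[
\|4x_{ij}\|\ge\frac1{Na_ia_j}\ge D^{-1/2}\ge e^{-\pi y_{ij}}.
\]

Put $u_i=\sqrt{\pi H}/a_i$, so that $2\pi y_{ij}=u_iu_j$. Then \eqref{eq:cusp} gives
\begin{equation}\label{eq:entries}
\Phi(\fa_i\fa_j)=6(2\pi H)^k\,a_i^{-k}a_j^{-k}\,c_{ij}e^{-u_iu_j},\qquad \frac{1}{12\sqrt D}\le|c_{ij}|\le1.
\end{equation}
The $a_i$ are distinct odd integers, so
\[
u_{i+1}-u_i=\sqrt{\pi H}\,\frac{a_i-a_{i+1}}{a_ia_{i+1}}\ge\frac{2\sqrt{\pi H}}{X^2}=2\sqrt{\pi\log D}.
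\]
We apply Lemma \ref{lem:det} with $\Delta=2\sqrt{\pi\log D}$ and $\kappa=1/(12\sqrt D)$. Its hypothesis \eqref{eq:gap} holds, since $n\le D$ and
\[
4n\kappa^{-2}=576\,nD\le576D^2\le D^{4\pi}=\exp(\Delta^2).
\]
Hence $(c_{ij}e^{-u_iu_j})$ is non-singular. The remaining factors in \eqref{eq:entries} only rescale rows and columns, so $(\Phi(\fa_i\fa_j))$ is non-singular too. Proposition \ref{prop:rank} completes the proof. \qed

\section{A determinant with a dominant term}\label{sec:det}

This section does not depend on the rest of the paper.

\begin{lemma}\label{lem:det}
Let $\Delta,\kappa>0$. Let $u_1,\dots,u_n$ be real numbers with $u_{i+1}-u_i\ge\Delta$, and let $c_{ij}$ be complex numbers with $\kappa\le|c_{ij}|\le1$. If
\begin{equation}\label{eq:gap}
\exp(\Delta^2)\ge4n\kappa^{-2},
\end{equation}
then the matrix $(c_{ij}e^{-u_iu_j})_{1\le i,j\le n}$ is non-singular.
\end{lemma}

\begin{proof}
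Reverse the order of the columns. The entries become $m_{ij}=c_{i,n+1-j}\,e^{u_iv_j}$, where the numbers $v_j=-u_{n+1-j}$ also satisfy $v_{j+1}-v_j\ge\Delta$. For a permutation $\sigma$, put
\[
w(\sigma)=\prod_{i=1}^n|m_{i,\sigma(i)}|,
\]
and let $\ell(\sigma)$ be its number of inversions.

If $\sigma$ is not the identity, there is an $i$ with $\sigma(i)>\sigma(i+1)$. Let $\sigma'$ be obtained by exchanging these two values, so that $\ell(\sigma')=\ell(\sigma)-1$. The products $w(\sigma)$ and $w(\sigma')$ differ in only two factors, and
\[
\frac{w(\sigma)}{w(\sigma')}\le\kappa^{-2}\exp\Big(-(u_{i+1}-u_i)(v_{\sigma(i)}-v_{\sigma(i+1)})\Big)\le\kappa^{-2}\exp(-\Delta^2)\le\frac1{4n}.
\]
By induction, $w(\sigma)\le(4n)^{-\ell(\sigma)}w(\mathrm{id})$. A permutation with $\ell$ inversions is a product of $\ell$ adjacent transpositions, so there are at most $n^\ell$ such permutations. Therefore
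\[
|\det(m_{ij})|\ge w(\mathrm{id})-\sum_{\sigma\ne\mathrm{id}}w(\sigma)\ge w(\mathrm{id})\Big(1-\sum_{\ell\ge1}4^{-\ell}\Big)=\frac23\,w(\mathrm{id})>0.\qedhere
\]
\end{proof}

\section{Small split primes}\label{sec:primes}

It remains to bound $|\mathcal A|$ from below, and it is enough to count its prime elements. Let $\chi_K$ be the quadratic Dirichlet character of conductor $D$ attached to $K$.

\subsection{A consequence of the explicit formula}
The following lemma is standard.

\begin{lemma}\label{lem:primes}
Let $0<\eta\le1/8$. Suppose that $L(s,\chi_K)$ has no zero with $\mathrm{Re}(s)>1-\eta$ and $|\mathrm{Im}(s)|\le D$. If $D$ exceeds an effective constant depending only on $\eta$, and $(\log D)^{3/\eta}\le Y\le D$, then at least $Y/(3\log Y)$ odd primes $p\le Y$ split in $K$.
\end{lemma}

\begin{proof}
By the functional equation, every non-trivial zero $\rho$ with $|\mathrm{Im}(\rho)|\le D$ satisfies $\eta\le\mathrm{Re}(\rho)\le1-\eta$. There are $O(\log D)$ such zeros in each horizontal strip of height one. The explicit formula \cite[Chapter 19]{Dav}, truncated at height $Y$, thus gives
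\[
\sum_{m\le Y}\Lambda(m)\chi_K(m)\ll_\eta Y^{1-\eta}(\log D)^2\le\frac{Y}{\log D}.
\]
Higher prime powers contribute $O(Y^{1/2})$ to this sum, and $\sum_{p\mid D}\log p\le\log D$. By the prime number theorem,
\[
2\sum_{\substack{2<p\le Y\\ p\text{ split}}}\log p=\sum_{p\le Y}\big(1+\chi_K(p)\big)\log p+O(\log D)=(1+o(1))Y
\]
as $D\to\infty$, uniformly in $Y$ and effectively. The lemma follows because $\log p\le\log Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use the following theorem from \cite{OpenAI}: \emph{no Dirichlet $L$-function has a zero in the half-plane $\mathrm{Re}(s)>7/8$.} So the hypothesis of Lemma \ref{lem:primes} holds with $\eta=1/8$, for every $D$.

By \eqref{eq:X} and the assumption $N\le D^{1/2}(\log D)^{-100}$, we have $(\log D)^{24}\le X\le D^{1/8}$. For large $D$, Lemma \ref{lem:primes} with $Y=X$ gives
\begin{equation}\label{eq:count}
|\mathcal A|\ge\frac{X}{3\log X}\ge\frac{8X}{3\log D}\ge2\Big(\frac{D}{N^2}\Big)^{1/8}(\log D)^{-5/4}.
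\end{equation}
Now apply Theorem \ref{thm:precise} with $k=0$. \qed

\smallskip
Taking a general $k$ in the last step gives the same lower bound for the family $\Psi_k$, with a threshold for $D$ that depends on $t$ and $k$.

\subsection{Almost all discriminants}
Finally we justify the remark in the introduction about dispensing with \cite{OpenAI}. Let $Z(\sigma,T,\chi)$ count the zeros of $L(s,\chi)$ with $\mathrm{Re}(s)\ge\sigma$ and $|\mathrm{Im}(s)|\le T$. For $4/5\le\sigma\le1$ and $Q,T\ge2$, Montgomery \cite[Theorem 12.2]{Mont} proved that
\[
\sum_{q\le Q}\ \sum_{\substack{\chi\bmod q\\ \text{primitive}}}Z(\sigma,T,\chi)\ll(Q^2T)^{2(1-\sigma)/\sigma}(\log QT)^{14}.
\]
Given $0<\varepsilon<1/2$, take $\eta=\varepsilon/10$, $\sigma=1-\eta$ and $T=Q$. The right hand side is then $O_\varepsilon(Q^\varepsilon)$. So the hypothesis of Lemma \ref{lem:primes} fails for at most $O_\varepsilon(Q^\varepsilon)$ of the discriminants with $D\le Q$. If $N\le D^{1/2-\varepsilon}$ and $D$ is large in terms of $\varepsilon$, then $X\ge(\log D)^{3/\eta}$. Hence \eqref{eq:count} and \eqref{eq:main} hold for all the remaining $D$ that are large in terms of $t$ and $\varepsilon$.

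\end{document}
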